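\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{mainthm}{Linear Bound Theorem}
\newtheorem*{draglem}{Area Dragging Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}

\title[A linear bound for the number of ends]{The number of ends of an embedded minimal surface in $\R^3$ is at most linear in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete embedded minimal surface in $\R^3$ of finite topology and genus $g$ has at most $C(g+1)$ ends, for a universal constant $C$. This is the Hoffman--Meeks bound up to the value of the constant. When there are at least two ends, the total curvature and the Morse index are comparable to $g+1$.
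\end{abstract}
\maketitle

\section{Introduction}

An old question in minimal surface theory asks which topological types occur among the complete, connected, embedded minimal surfaces of $\R^3$. For finite topology several restrictions are known. Such a surface is proper \cite{CM1}, and if it has at least two ends its total curvature is finite \cite{Co}. In genus zero it is a plane, a helicoid or a catenoid \cite{LR,MR}. With exactly two ends it is a catenoid \cite{S}.

Hoffman and Meeks conjectured that the genus $g$ and the number of ends $r$ always satisfy $r\le g+2$. This is open already for $g=1$. The best general result is due to Meeks, P\'erez and Ros \cite{MPR2}: for each $g$ there is some bound on $r$; see also the survey \cite{P}. Their proof keeps $g$ fixed and gives no rate of growth for the bound.

In this paper we show that the growth is at most linear, as the conjecture predicts.

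\begin{mainthm}
There is a constant $C$ with the following property. Let $M\subset\R^3$ be a complete, connected, embedded minimal surface of finite genus $g$ with a finite number $r$ of ends. Then
$$r\le C(g+1).$$
If $r\ge2$, then moreover
\begin{enumerate}
\item $4\pi(g+1)\le\int_M|K|\le C(g+1)$,
\item $(2g+1)/3\le {\rm Index}(M)\le C(g+1)$.
\end{enumerate}
\end{mainthm}

We argue by contradiction and look at a point of $M$ chosen at random according to curvature. If $r$ is much larger than $g$, then near such a point $M$ is close to a catenoid, a helicoid or a Riemann example. The ends carry half of the total curvature, and this forces a typical end to be close to a slit plane, with a small catenoid or helicoid at each tip of the slit. Both possibilities contradict the fact that the ends have vertical flux.

The helicoid is the harder case, and one step there is in the spirit of the Dragging Lemma of Collin, Hauswirth and Rosenberg \cite{CHR}. They move a catenoid whose boundary stays outside a slab, and a minimal surface inside the slab has to follow it. Our slabs lie between the two lips of a slit. We know nothing about the topology of the part of $M$ inside them, so we use an area estimate. This carries the local picture of one helicoid through an unbounded number of scales, up to the other helicoid.

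Several ideas are borrowed. Area bounds in slabs go back to \cite{CKMR}, and the estimate in Section 2 is close to the volume doubling theorem of Colding and Minicozzi described in \cite{CM3}. The almost stability of nearby sheets is used in \cite{CM1}. Our version of it uses a two-point function in the manner of \cite{An,Br}; compare also \cite{CM2}. The counting argument of Claim 2 and the use of random limits and mass transport come from Benjamini and Schramm \cite{BS}. The flux obstructions are in the spirit of \cite{LR,MPR2}. We also rely on two deep theorems of Meeks, P\'erez and Ros, stated in Section 3.

\begin{remark}
The proof uses compactness and gives no numerical value for $C$. It does not prove the sharp inequality $r\le g+2$.
\end{remark}

\begin{remark}
Both hypotheses are needed. The Jorge--Meeks surfaces \cite{JM} are immersed, of genus zero, with any number of ends. The Riemann examples are embedded, of genus zero, with infinitely many ends.
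\end{remark}

\section{An area estimate in a slab}

Let $D(\rho)$ be the closed disk of radius $\rho$ about the origin of $\R^2$.

\begin{draglem}
For each $\eta>0$ there is $\delta>0$ such that the following holds. Let $\Sigma\subset D(1)\times[-\delta,\delta]$ be a compact embedded minimal surface, not necessarily connected, with $\partial\Sigma\subset\partial D(1)\times\R$. If the part of $\Sigma$ over $D(1/4)$ is a single graph with gradient at most $1$, then the part of $\Sigma$ over $D(1/2)$ is a single graph with gradient at most $\eta$.
\end{draglem}

\begin{proof}
Let $\rho=(x_1^2+x_2^2)^{1/2}$ and $h=\rho-\frac1{10}\cosh(10x_3)$. The level $h=0$ is a catenoid crossing the slab, and the other levels are obtained by moving its profile curve horizontally. On $\Sigma\cap\{\rho\ge1/8\}$ we have
$$\Delta h\le 8-10|\nabla x_3|^2,\qquad |\nabla h|^2\ge|\nabla\rho|^2-2\sinh(10\delta),$$
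and $|\nabla\rho|^2+|\nabla x_3|^2\ge1$. So for small $\delta$ the function $u=e^{-10h}$ satisfies
$$\Delta u=10u\,(10|\nabla h|^2-\Delta h)\ge10u.$$
The function $F=(u-e^{-8})_+^3$ vanishes near $\partial\Sigma$. It satisfies $\Delta F\ge0$ where $\rho\ge1/8$, and $\Delta F\ge c>0$ where $1/8\le\rho\le3/4$. Let $\zeta(\rho)$ be a cutoff equal to $0$ for $\rho\le1/8$ and to $1$ for $\rho\ge1/4$. Then $\zeta F$ is the restriction of a function on the slab with bounded Hessian, and $\int_\Sigma\Delta(\zeta F)=0$. Hence
$${\rm Area}(\Sigma\cap\{\rho\le3/4\})\le C\,{\rm Area}(\Sigma\cap\{\rho\le1/4\})\le C'.$$

Now take a sequence of such surfaces with $\delta\to0$. In $\{\rho<3/4\}$ a subsequence converges to a stationary integral varifold supported in the plane $x_3=0$. Its multiplicity is constant, and equals one over $D(1/4)$. By Allard's theorem \cite{Al} the convergence is smooth, with one sheet, over $D(1/2)$.
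\end{proof}

\section{Where the curvature lies}

From now on we suppose that there are surfaces $M_n$ as in the theorem with
$$r_n/(g_n+1)\to\infty .$$
We often drop the index $n$, and we pass to subsequences freely. By \cite{CM1,Co}, $M$ is proper and has finite total curvature. After a rotation its ends are asymptotic to horizontal planes or vertical half-catenoids, so their fluxes are vertical. Let $\mu$ be the area measure weighted by $|K|$. By \cite{JM},
$$\mu(M)=4\pi(g+r-1).$$
We write $N$ for the unit normal, $A$ for the second fundamental form, $d$ for intrinsic distance, $B_M$ for intrinsic balls and $B$ for Euclidean balls.

We use the following published results.

\smallskip
(A) \cite[Theorem 2.2]{MPR2}. Let $W\subset\R^3$ be closed and countable. Let $\Sigma_n\subset\R^3-W$ be compact, connected, embedded minimal surfaces of genus zero. Suppose that on each compact subset of $\R^3-W$, for large $n$, they have no boundary and uniformly bounded curvature. Then a subsequence converges in $\R^3-W$ to a lamination whose closure is either a union of planes or a single connected, properly embedded, nonflat minimal surface of genus zero.

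(B) \cite{MPR1}, together with \cite{Co,LR,MR}. A connected, properly embedded, nonflat minimal surface of genus zero in $\R^3$ is a catenoid, a helicoid or a Riemann example. We call these surfaces \emph{models}. They have bounded curvature. A Riemann example is periodic and has parallel planar ends. Each plane parallel to the ends and lying strictly between two consecutive ones meets it in a circle, and the flux along this circle is not orthogonal to the plane. The total curvature per end is $4\pi$.

(C) \cite{CS}. There is $\epsilon_0>0$ such that, if an intrinsic or extrinsic ball of radius $\rho$ in a minimal surface misses the boundary and has $\mu$-measure $\epsilon<\epsilon_0$, then $|A|^2\le C\epsilon/\rho^2$ on the ball of half the radius.

\smallskip
Define the \emph{scale} of $M$ at $p$ by
$$s(p)=\sup\{s>0:\ |A|\le1/s\ \hbox{ on } B_M(p,s)\}.$$
It is positive, finite and $1$-Lipschitz. A geodesic from $p$ of length at most $s(p)$ turns by at most one radian, so
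\begin{equation}\label{chord}
|p-q|\ge\tfrac45\,d(p,q)\quad\hbox{ if } d(p,q)\le s(p).
\end{equation}
We denote by $(M,p)$ the surface $(M-p)/s(p)$. Convergence of such surfaces means smooth convergence with multiplicity one on compact subsets of $\R^3$. This topology is separable and metrizable.

Fix $b=1/100$ and set
$$Q(p,q)=|q-p|^2+b\,\langle q-p,N(p)\rangle^2,\qquad t(p)^2=\min_{d(p,q)\ge s(p)}Q(p,q).$$
Thus $t(p)>0$ measures the distance from $p$ to the other sheets of $M$. Let $U=\{t<s/2\}$ and $T=M-U$. If $p\in U$, then \eqref{chord} shows that a minimizing $q$ has $d(p,q)>s(p)$. So all pairs near $(p,q)$ are admissible, $U$ is open, and $t$ is continuous on $U$.

Far out on an end, $s(p)=(1+o(1))|p|$. Another end passes within distance $O(\log|p|)$ of $p$, at intrinsic distance at least $(2-o(1))|p|$. Hence $T$ is compact.

\medskip
{\bf Claim 1:} If $f$ is Lipschitz, vanishes near $T$, and is constant outside a compact set, then
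$$\int_M f^2\,d\mu\le250\int_M|\nabla f|^2 .$$

{\it Proof.} Let $p\in U$ and let $q$ be a minimizer. Write $z=q-p=w+hN$, with $N=N(p)$ and $w\in T_pM$. At $p$ we have $|A||z|\le1/2$. Let $\alpha\in[0,\pi/2]$ be the angle between $T_pM$ and $T_qM$, and let $c=\cos\alpha$. Since $q$ is critical for $Q(p,\cdot)$, the vector $z+bhN$ is normal to $M$ at $q$. Therefore $|w|=|z+bhN|\sin\alpha$, which gives
$$|w|^2\ge Q\sin^2\alpha,\qquad |A||w|\le\sin\alpha .$$

Choose orthonormal bases $e_i$ of $T_pM$ and $e_i'$ of $T_qM$ with $e_1=e_1'$ and $\langle e_2,e_2'\rangle=c$. Put $\lambda=(1+c)/2$. For $\xi\in\R^2$ small, move $p$ to $\exp_p(\sum\xi_ie_i)$ and $q$ to $\exp_q(\lambda\sum\xi_ie_i')$. Then $z$, $h$ and $Q$ become smooth functions on $M$ near $p$, and $Q\ge t^2$ with equality at $p$. We compute at $p$.

We have $\partial_iz=\lambda e_i'-e_i$, and $\Delta z=0$ by minimality. So
$$\Delta|z|^2=(1-c)(3+c)\le3\sin^2\alpha .$$
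Next, $\partial_ih=\lambda\langle e_i',N\rangle+\langle w,\partial_iN\rangle$, so $|\nabla h|\le2\sin\alpha$. Since $\Delta N=-|A|^2N$ and $A$ is trace free,
$$\Delta h=2\lambda(1-c)\langle\partial_1N,e_1\rangle-|A|^2h .$$
Also $|A|^2Q\le\sin^2\alpha+2|A|^2h^2$. Hence
$$\Delta h^2\le10\sin^2\alpha-2|A|^2h^2\le11\sin^2\alpha-|A|^2Q .$$
The motion of $q$ does not contribute to $\nabla Q$, so $\partial_iQ=-2\langle w,e_i\rangle+2bh\langle w,\partial_iN\rangle$. Thus $|\nabla Q|^2\ge4(1-b)^2Q\sin^2\alpha$. Altogether,
$$\Delta Q\le(3+11b)\sin^2\alpha-b|A|^2Q\le\frac45\,\frac{|\nabla Q|^2}{Q}-b|A|^2Q .$$
This says that $(\Delta+|A|^2/500)\,Q^{1/5}\le0$ at $p$.

Suppose $-\Delta-|A|^2/500$ had a negative first Dirichlet eigenvalue on a compact domain in $U$, with eigenfunction $\phi>0$. At a maximum point of $\phi/t^{2/5}$, a multiple of $Q^{1/5}$ would touch $\phi$ from above, which is impossible. As $|A|^2=2|K|$, the claim follows for $f$ of compact support. Since $M$ has quadratic area growth, a logarithmic cutoff at infinity gives the general case. \qed

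\medskip
Let $P\subset T$ be a maximal set such that the disks $B_M(p,s(p)/10)$, $p\in P$, are disjoint, and let $m=\#P$. The disks $B_M(p,s(p)/4)$ cover $T$. By \eqref{chord} and the definition of $T$, for distinct $p,q\in P$ we have
\begin{equation}\label{sep}
|p-q|\ge s(p)/20,\qquad M\cap B(p,2s(p)/5)\subset B_M(p,s(p)/2).
\end{equation}
Let $f_p^0$ be the function of $d(\cdot,p)$ that is $0$ up to $s(p)/2$, is $1$ from $s(p)$ on, and is linear in between. Its energy and $\mu(B_M(p,s(p)))$ are bounded by a universal constant. Claim 1, applied to $\min_pf_p^0$, gives
\begin{equation}\label{mum}
\mu(M)\le Cm,\qquad\hbox{and so}\qquad g=o(m).
\end{equation}

\medskip
{\bf Claim 2:} Given $\delta>0$, there are sets $P_n'\subset P_n$, with $\#(P_n-P_n')\le\delta m_n$, such that for every choice of $p_n\in P_n'$ a subsequence of $(M_n,p_n)$ converges to a model.

{\it Proof.} Let $Z\subset\R^3$ be finite and $k\ge1$. Say that $p\in P$ \emph{splits $Z$ at level $k$} if $B(p,ks(p))$ contains two points of $Z$ at distance at least $s(p)/k$. We first show that at most $C(k)\,\#Z$ points of $P$ do so.

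Order $Z$ so that each $z_j$ is as far as possible from the set of its predecessors, and call this distance $d_j$, with $d_1=\infty$. Every point of $Z$ is within $s(p)/4k$ of some $z_j$ with $d_j\ge s(p)/4k$. So if $p$ splits $Z$, there are two such points $z_i,z_j$ in $B(p,2ks(p))$, with $i<j$. Then $s(p)/4k\le d_j\le4ks(p)$. By \eqref{sep}, a given $j$ arises in this way from at most $C(k)$ points $p$.

We apply this to two kinds of sets. Consider the balls $B$ for which $M\cap B$ has positive genus. Choose disjoint ones successively, each of radius at most twice the infimum of the radii still available. The process stops after at most $g$ steps. Let $Z_0$ be the set of centers. If $M\cap B(x,\rho)$ has positive genus, then $B(x,\rho)$ meets a chosen ball of radius at most $2\rho$, so ${\rm dist}(x,Z_0)\le3\rho$. In the same way, for $\tau>0$ we get a set $Z_\tau$ of at most $\mu(M)/\tau$ points such that $\mu(B(x,\rho))>\tau$ implies ${\rm dist}(x,Z_\tau)\le3\rho$.

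For each integer $k\geq 1$ we discard three families of points of $P$.

(i) Discard the points that split $Z_{\tau(k)}$ at level $k$. By \eqref{mum} we can fix $\tau(k)$, independently of $n$, so that there are at most $2^{-k-1}\delta m$ of them.

(ii) Discard the points that split $Z_0$ at level $10k$. There are $o(m)$ of them.

(iii) Let $p$ be a remaining point. If $Z_0$ misses $B(p,4ks(p))$, put $S_p=B(p,ks(p))$; then $M\cap S_p$ has genus zero. Otherwise choose $z\in Z_0\cap B(p,4ks(p))$, put
$$S_p=B(p,ks(p))-\overline B(z,s(p)/k),$$
and discard $p$ if $M\cap S_p$ has positive genus. On such a shell the distance to $Z_0$ lies between $s(p)/2k$ and $5ks(p)$. So shells that meet have comparable scales, and by \eqref{sep} each meets at most $C(k)$ others. Hence we discard at most $C(k)g=o(m)$ points.

For large $n$, at most $2^{-k}\delta m$ points are discarded at level $k$. Let $k_n\to\infty$ slowly, and let $P_n'$ be the set of points kept at all levels $k\le k_n$.

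Take $p_n\in P_n'$ and normalize so that $p_n=0$ and $s(p_n)=1$. We may assume that $\mu_n(B)$ converges in $[0,\infty]$ for each ball $B$ in a countable base. By (i), there is at most one point all of whose neighborhoods have infinite limit mass. So the points all of whose neighborhoods have limit mass at least $\epsilon_0$ form a closed countable set. Add to it the limit of the inner centers $z_n$ of the shells $S_{p_n}$, if it is finite, and call the result $W$. After arbitrarily small translations, $M_n$ misses $W$. By (C), a subsequence of $M_n$ converges to a lamination $\calL$ of $\R^3-W$.

Shrink $S_{p_n}$ slightly so that it is closed and its boundary is transverse to $M_n$. We may apply (A) to any sequence of components of $M_n\cap S_{p_n}$. It follows that the closure of each leaf of $\calL$ is a plane or, by (B), a model. Two distinct such surfaces can meet only in the countable set $W$, so they are disjoint by the maximum principle. By the strong halfspace theorem \cite{HM}, $\overline\calL$ is a single model or a union of parallel planes.

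By \eqref{chord} and \eqref{sep}, $M_n$ meets a fixed small ball about $0$ in a single graph. So the surface $L\subset\overline\calL$ through $0$ has a neighborhood free of other leaves, and the multiplicity of the convergence is one near $0$. Since $L-W$ is connected, the multiplicity is one on all of $L-W$.

Let $y\in W\cap L$. A sphere about $y$ of small radius $\rho$ that misses $W$ meets $M_n$ in one curve, of length close to $2\pi\rho$. The area of $M_n$ inside is at most $\rho/2$ times this length. By Allard's theorem the convergence is smooth at $y$ too. Since $s(0)=1$, $L$ is not flat. So $\overline\calL=L$ is a model. Finally, by the convex hull property, $M_n$ does not accumulate at points of $W-L$. \qed

\medskip
{\bf Claim 3:} Given $\delta>0$, there are sets $X_n\subset M_n$, with $\mu(M_n-X_n)\le\delta\mu(M_n)$ for large $n$, such that for every choice of $x_n\in X_n$ a subsequence of $(M_n,x_n)$ converges to a model.

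{\it Proof.} Choose $p\in P_n$ uniformly at random. By Claim 2 and Prokhorov's theorem, we may assume that $(M_n,p)$ converges in law to a random model. So there is $c>0$ such that $\mu(B_M(p,s(p)/10))>c$ for at least half of the points of $P$. Hence $m\le C\mu(M)$.

Let $\Lambda\ge2$. Call $p\in P$ \emph{regular} if $s>s(p)/\Lambda$ on $\overline B_M(p,2\Lambda s(p))$. Models have bounded curvature. So for large $n$ there are at most $\epsilon(\Lambda)m$ irregular points, where $\epsilon(\Lambda)\to0$ as $\Lambda\to\infty$. For irregular $p$ let $f_p=f_p^0$. For regular $p$ let $f_p$ be $\log(d(\cdot,p)/s(p))/\log\Lambda$, truncated to $[0,1]$. Put $f=\min_pf_p$. The irregular points contribute at most $C\epsilon(\Lambda)m$ to the energy of $f$.

For $q\in P$, let $V_q$ be the set of points whose nearest point of $P$ is $q$, and let $\rho=d(\cdot,q)$ on $V_q$. The set $V_q$ is star-shaped. In polar coordinates its area element $J$ satisfies $J''=|K|J$, so $J\le\rho J'$. Hence the level curves of $\rho$ in $V_q$ have length at most $(2\pi+\mu(V_q))\rho$.

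Suppose $x\in V_q$ and $0<f(x)=f_p(x)<1$ with $p$ regular. Then $\rho(x)\le d(x,p)\le\Lambda s(p)$, so $s(q)>s(p)/\Lambda$. Therefore $s(q)/2\le\rho(x)\le\Lambda^2s(q)$ and $|\nabla f_p|(x)\le1/(\rho(x)\log\Lambda)$. So the regular points contribute at most
$$\sum_{q\in P}(2\pi+\mu(V_q))\,\frac{\log(2\Lambda^2)}{\log^2\Lambda}\le\frac{Cm}{\log\Lambda}.$$

By Claim 1, the disks $B_M(p,\Lambda s(p))$ with $p$ regular cover $M$ except for a set of measure at most $C(\epsilon(\Lambda)+1/\log\Lambda)\mu(M)$. Fix $\Lambda$ so that this is less than $\delta\mu(M)/2$. Each of these disks has measure at most $C(\Lambda)$. Apply Claim 2 with a sufficiently small constant, and let $X_n$ be the union of the disks with $p\in P_n'$ regular. \qed

\section{The ends near a typical point}

Since $K<0$ off a discrete set and $r\ge3$, the loop around the $i$-th end is homotopic to a unique closed geodesic $\sigma_i$. These geodesics are simple and disjoint, and they bound disjoint annular ends $E_i$. On $E_i$ we have global Fermi coordinates, and we write $u$ for the distance to $\sigma_i$. By Gauss--Bonnet, $\mu(E_i)=2\pi$. So the set $\calE=\bigcup E_i$ satisfies
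\begin{equation}\label{half}
\mu(\calE_n)/\mu(M_n)\to1/2 .
\end{equation}
We call the highest and the lowest end \emph{extreme}.

\begin{lemma}\label{flux}
Let $\beta$ be a loop in $M$ freely homotopic to $\sigma_i$. Push $\beta$ slightly off $M$ to one side. Let $\Omega$ be a compact piecewise smooth $2$-chain bounded by the pushed loop and transverse to $M$. Then the flux of $M$ across $\Omega$ is vertical. If $\Omega\cap M=\emptyset$, then $E_i$ is extreme.
\end{lemma}

Here the flux is the integral along $\Omega\cap M$ of the unit conormal of $M$ that points to the positive side of $\Omega$.

\begin{proof}
Push $E_i$ and the homotopy off $M$ to the same side, and add them to $\Omega$. We get a locally finite $2$-cycle in $\R^3$. So there is an integer valued function $\chi$, locally constant off the cycle, that jumps by one across it. On $M$ it jumps only along $\Omega\cap M$, and it is constant far out on each end. By the divergence theorem the flux across $\Omega$ is an integer combination of the fluxes of the ends.

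If $\Omega\cap M=\emptyset$, then $\chi$ is constant on $M$. Outside a large ball, $\chi$ has different values above and below the pushed copy of $E_i$. So all the ends lie on one side of this copy.
\end{proof}

\begin{lemma}\label{flat}
Let $E\subset M_n$ be one of the annuli $E_i$, for each $n$. Normalize so that $\sigma=\partial E$ passes through $0$ and has length $2$. Suppose $\mu(E\cap\{u\ge\eta\})\to0$ for each $\eta>0$. Then a subsequence converges, smoothly on $\{u>0\}$ and uniformly up to $\sigma$, to the exterior of a compact convex set $\calC$ of perimeter $2$ in a horizontal plane.

Suppose also that subsets of $\sigma$ converge to a point $y$, and that their normal rays sweep out curvature at least $\kappa-o(1)$. Then the normal cone of $\calC$ at $y$ has angle at least $\kappa$. In particular $\kappa\le\pi$.
\end{lemma}

\begin{proof}
By (C), $|A|\to0$ on $\{u\ge\eta\}$. A curve $u={\rm const}>0$ has positive geodesic curvature, whose integral tends to $2\pi$, and its length tends to $2+2\pi u$. So these curves converge to parallel closed convex curves in one plane. Let $\calC$ be the intersection of the disks they bound.

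On $\{u\ge1\}$, with the puncture filled in, the Gauss map is holomorphic. The area of its image tends to zero and the image of the boundary shrinks to a point. So the whole image shrinks to that point. The normal at the puncture is vertical, hence the plane is horizontal.

The given normal rays meet $\{u=1\}$ in a set of length at least $\kappa-o(1)$. In the limit this set lies on the unit circle about $y$, inside the normal cone. Since $\calC$ is not a point, this cone has angle at most $\pi$.
\end{proof}

Suppose now that $(M_n,x_n)$ converges to a model $L$. Since $\mu(L)>2\pi$, the points of $\calE_n$ in a bounded set stay at bounded distance from $\partial\calE_n$. The strips $\{u\le1\}$ are embedded and disjoint, so $\partial\calE_n$ has locally bounded length. Thus a subsequence of $\calE_n$ converges to a locally finite union of \emph{regions} of $L$ with disjoint interiors. Each region is bounded by a geodesic, has global Fermi coordinates, and has curvature $\kappa\in(0,2\pi]$. It is an annulus if the length of the corresponding $\sigma_i$ is $O(s(x_n))$, and a half-plane otherwise.

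Choose $x\in M_n$ at random with law $\mu/\mu(M_n)$. Use local Hausdorff convergence for closed sets. By Claim 3 we may assume that the normalized triple $(M_n,\calE_n,x)$ converges in law to a probability measure $\nu$. This measure is carried by pointed models with a family of regions as above. We need two standard properties of such limits; see \cite[Section 3.2]{BS} and \cite{AB}.

\smallskip
(P1) Suppose a Borel set has $\nu$-measure greater than $a$. Then there are sets $X_n\subset M_n$, with $\mu(X_n)\ge a\mu(M_n)$ for large $n$, such that every sequence $x_n\in X_n$ has a subsequence converging to an element of the set. Indeed, choose a compact subset of measure greater than $a$. Let $X_n$ consist of the points whose triple is within $\epsilon_n$ of it, where $\epsilon_n\to0$ slowly.

(P2) (Mass transport.) Let $F(x,y)\ge0$ be a Borel function of a surface, a closed subset and two points, invariant under translations and dilations. Then
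$$\iint F(x,y)\,d\mu(y)\,d\nu=\iint F(y,x)\,d\mu(y)\,d\nu,$$
where $x$ is the base point. On $M_n$ this is Fubini's theorem. It passes to the limit when $F$ is bounded, continuous, and supported on pairs for which $|x-y|\le\Lambda\min(s(x),s(y))$ and the balls $B(x,\Lambda s(x))$, $B(y,\Lambda s(y))$ have bounded $\mu$-measure. Such functions determine the two measures. In particular, a property that holds almost surely at the base point holds almost surely at $\mu$-almost every point.

\medskip
{\bf Claim 4:} Almost surely, every region is a half-plane with $\kappa\le\pi$.

{\it Proof.} By (P2) it suffices to consider a region that has the base point in its interior. If this region is of a given type with positive probability, then the sets $X_n$ of (P1) lie in $\calE_n$ for large $n$. So they meet at least $ar$ of the ends, for some $a>0$.

Suppose the type is that of an annulus. Then we can obtain an annular region as a limit of ends $E$ that are not extreme. The model is not a helicoid. If it is a catenoid, then $\sigma$ converges to the waist, and a disk inside the waist contradicts Lemma \ref{flux}.

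If it is a Riemann example, the region is one of its planar ends. This end is horizontal, by the Gauss map argument of Lemma \ref{flat} applied to $\{u\ge R\}$ with $R$ large. Push a large loop on this end up to a horizontal plane between it and the next end, and fill it with the planar disk. This disk meets $M$ in one curve, close to a circle of the model. Its flux is not vertical, which again contradicts Lemma \ref{flux}.

Now suppose the type is that of a half-plane with $\kappa>\pi$. Let $I_n$ be the set of ends that meet $X_n$. For ends in $I_n$, the ratio $\min_\sigma s/{\rm length}(\sigma)$ tends to zero uniformly. Fix $\eta>0$, and let $Y_n$ be the union over $I_n$ of the sets $\{u\ge\eta\,{\rm length}(\sigma)\}$.

We claim $\mu(Y_n)=o(r)$. Otherwise Claim 3 gives $y_n\in Y_n$ such that $(M_n,y_n)$ converges to a model. Then $u(y_n)=O(s(y_n))$, so ${\rm length}(\sigma)=O(s(y_n))$. Thus $\sigma$ stays in a compact part of this model, and the ratio above does not tend to zero.

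Since $\#I_n\ge ar$, a diagonal argument gives ends in $I_n$ that satisfy the hypothesis of Lemma \ref{flat}. That lemma gives $\kappa\le\pi$, a contradiction. \qed

\medskip
After scaling, the helicoid has the metric $d\xi^2+(1+\xi^2)d\theta^2$ with $(\xi,\theta)\in\R^2$. The catenoid has the same metric with $\theta$ taken modulo $2\pi$. We call $\{\xi>0\}$ and $\{\xi<0\}$ the two \emph{halves}. The \emph{sector} of a half over an interval $I$ of values of $\theta$ has $\mu$-measure $|I|$.

By Clairaut's relation, a geodesic in the $(\xi,\theta)$ plane either meets or is asymptotic to $\{\xi=0\}$, or is a graph over a bounded open interval $I$ with $|\xi|\to\infty$ at both endpoints. In the first case both of its sides have infinite curvature. So a half-plane region is the outer side of such a graph, and Gauss--Bonnet gives $|I|=\pi+\kappa$. Different regions lie in disjoint sectors.

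Call a catenoid or helicoid \emph{tiled} if all its regions are half-planes with $\kappa=\pi$ and the closures of their sectors cover it. Then each half of a catenoid carries one region, and each half of a helicoid carries one region per turn.

\medskip
{\bf Claim 5:} Almost surely, the limit is a tiled catenoid or a tiled helicoid.

{\it Proof.} We assign to the regions $H$ disjoint sets $H^*$. In a catenoid or helicoid, $H^*$ is the sector of $H$, so $\mu(H^*)=\pi+\kappa$.

In a Riemann example, the subset $\{u>R\}$ of $H$ is connected and the injectivity radius there is at least $R$. For large $R$ it therefore lies in a single planar end. Its area within distance $\rho$ of a fixed point is at least $(\pi+\kappa-o(1))\rho^2/2$, which is more than half of the area of that end. So different regions determine different ends. Let $H^*$ be the part of the surface between the two planes halfway from this end to its neighbors. Then $\mu(H^*)=4\pi$.

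Let $F(x,y)=1/\mu(H^*)$ if $x\in H$ and $y\in H^*$ for some region $H$, and $F=0$ otherwise. By \eqref{half} the base point lies in a region with probability at least $1/2$. So the left side of (P2) is at least $1/2$. On the right side, the inner integral is $\kappa/\mu(H^*)$ if $x\in H^*$, and is zero if $x$ lies in no $H^*$. By Claim 4 it is at most $1/2$, with equality only in a catenoid or helicoid and only when $\kappa=\pi$. So equality holds almost surely at the base point, and hence at almost every point. \qed

\medskip
In a tiled model, each ray $\theta={\rm const}$ that bounds a sector lies in a \emph{channel} of bounded width between two boundary geodesics. In a catenoid the two sides of a channel belong to the same region. In a helicoid they belong to consecutive regions. We need to follow channels in $M$ after they leave the model, and we do this with the cut locus.

Let $\Gamma\subset M-\calE$ be the set of points with at least two shortest paths to $\calE$. In the universal cover, the distance functions to the lifts of the $\sigma_i$ are smooth off these lifts, and have distinct gradients where they are equal. So $\Gamma$ is a finite graph, and a vertex $v$ with $k_v\ge3$ shortest paths has valence $k_v$. The surface retracts onto $\Gamma$, so
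\begin{equation}\label{euler}
\sum_v(k_v-2)=2(2g-2+r).
\end{equation}
As a point goes around $\sigma_i$, the first point of $\Gamma$ on its inward normal geodesic traces a closed edge path. We call it the \emph{circuit} of $E_i$. Since $\Gamma$ is connected and is not a circle, each circuit contains a vertex.

\medskip
{\bf Claim 6:} For large $n$ there is an end $E$ of $M_n$, not extreme, with the following property. For every choice of vertices $v_n$ on its circuit, a subsequence of $(M_n,\calE_n,v_n)$ converges to a tiled model.

{\it Proof.} Let $\psi_v(x)=\max(0,1-2d(v,x)/s(v))$ and
$$\varphi(x)=\sum_v(k_v-2)\,\frac{\psi_v(x)}{\int\psi_v\,d\mu}.$$
By \eqref{euler}, the mean of $\varphi$ on $M_n$ tends to $1/2\pi$.

Define $\Gamma$ and $\varphi$ in the same way in a tiled model. Far out in a channel, $\Gamma$ is a single edge. So in a tiled catenoid $\Gamma$ has one cycle and two unbounded edges, and $\sum(k_v-2)=2$. The catenoid has measure $4\pi$, so the mean of $\varphi$ is $1/2\pi$. A tiled helicoid is an isometric covering of a tiled catenoid, so the mean over a period is again $1/2\pi$. Apply (P2) to the function equal to $\varphi(x)$ when $|\theta(x)-\theta(y)|<\pi$ and to zero otherwise. We get $\int\varphi\,d\nu=1/2\pi$.

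Along a sequence converging to a tiled model, the distance functions to the boundary geodesics converge smoothly. Near a vertex of valence $k$ of the limit, $\Gamma_n$ is a tree with $k$ outgoing edges, so its numbers $k_v-2$ add up to $k-2$. No other vertices of $\Gamma_n$ remain in compact sets. Hence $\varphi$ converges along the sequence.

Thus the functions $\varphi$ on $M_n$ converge in law, and their means converge to the mean of the limit. They are therefore uniformly integrable. Take $X_n$ from (P1) for the set of tiled models, with $a$ so close to $1$ that $\int_{M-X_n}\varphi\,d\mu\le r/10$.

The vertices $v$ with $B_M(v,s(v)/2)\cap X_n=\emptyset$ then satisfy $\sum(k_v-2)\le r/10$. Since $k_v\le3(k_v-2)$, they lie on at most $3r/10$ circuits. Choose $E$ among the other ends, avoiding the two extreme ones. \qed

\section{Proof of the Linear Bound Theorem}

A \emph{tip} of a sequence of ends is a sequence of boundary points $x$ such that $(M,x)$ converges to a model and the end, along the boundary arc centered at $x$, converges to a half-plane with $\kappa=\pi$. We identify two tips if their distance along the boundary is $O(s(x))$.

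Suppose an end has two distinct tips. Their scales are small compared with the length of its boundary, and together they exhaust its curvature $2\pi$. So there is no third tip, and Lemma \ref{flat} applies. The two tips cannot converge to the same point of $\calC$, since this would give $\kappa=2\pi$. Hence:

\smallskip
$(*)$ {\it If an end has two distinct tips, then $\calC$ is a segment and the tips converge to its endpoints. In particular the two tips do not lie in the same model.}
\smallskip

Let $E$ be the end given by Claim 6, and $\sigma=\partial E$. Each vertex of its circuit gives a tip of $E$ in a tiled model. Start with one tip $x$, with region $H$. Follow the circuit in either direction. It leaves the model of $x$ along an edge $e$ that runs through a channel. At its other endpoint, $e$ arrives through a channel of a tiled model, and we get a tip $z$ of $E$. The end $E'$ on the other side of $e$ also has a tip at each endpoint of $e$.

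We claim $z\ne x$. Otherwise $e$ returns to the model of $x$ through a channel adjacent to $H$. A channel carries only one end of one edge, so this is not the channel by which $e$ left. Then the model is a helicoid, and the two neighbors of $H$ are both tips of $E'$. This contradicts $(*)$.

So $E$ has exactly two tips $x$ and $z$. They divide $\sigma$ into two arcs $c$ and $c'$, and between the two models each arc faces a single edge of $\Gamma$. We normalize the length of $\sigma$ to be $2$. Then $s(x),s(z)\to0$, and by $(*)$ both arcs converge to one horizontal segment of length $1$.

Cut $e$ at two points far out in its two channels. Let $R$ be the union of the shortest paths to $\calE$ from the part of $e$ in between. It is a geodesic hexagon with four right angles and two angles close to $\pi$. By Gauss--Bonnet, $\mu(R)$ is as small as we wish when the cuts are far enough out and $n$ is large. The same holds for the edge facing the other arc.

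If the model at $x$ is a catenoid, then $E'=E$. By $(*)$, the two sides of the channel at $z$ then belong to the same region, so the model at $z$ is a catenoid. By symmetry there are just two cases.

\medskip
{\bf Case 1: two catenoids.} Let $\gamma_1,\gamma_2\subset M$ be plane curves close to the two waists. The end $E$, the strip $R$ and the two half-necks form a surface $Y$ bounded by $\gamma_1\cup\gamma_2$. It is a compact annulus $\overline Y$ with one puncture.

Push $\overline{Y-E}$ off $M$ to one side, and cap the two pushed curves $\gamma_j$ by disks. A cap misses $M$ if the curve was pushed into the neck. Otherwise it meets $M$ in one curve, homotopic to $\gamma_j$. Since $E$ is not extreme, Lemma \ref{flux} shows that neither side pushes both curves into their necks. So each side pushes exactly one curve outward, and Lemma \ref{flux} shows that $\gamma_1$ and $\gamma_2$ both have vertical flux. The two catenoids are therefore vertical. We may take $\gamma_1,\gamma_2$ to be strictly convex transverse sections by horizontal planes.

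Let $(G,\omega)$ be the Gauss map and the height differential of $Y$, oriented so that $G=0$ at the puncture. All fluxes of $Y$ are vertical, so
$$F_+=\int G\omega,\qquad F_-=\int G^{-1}\omega$$
are single valued. The function $F_+$ is holomorphic on $\overline Y$. The function $F_-$ has one simple pole, at the puncture.

Along $\gamma_j$ the form $\omega$ is imaginary and nonzero, and $\arg G$ turns once, strictly monotonically. So $F_+(\gamma_j)$ and $F_-(\gamma_j)$ are convex Jordan curves with opposite orientations. By the argument principle, $F_+$ takes a generic value at most twice, and at least one curve $F_+(\gamma_j)$ is positively oriented. Then at most one curve $F_-(\gamma_j)$ is positively oriented. So $F_-$ also takes a generic value at most twice. It follows that neither $G\omega$ nor $G^{-1}\omega$ has a multiple zero.

By the Poincar\'e--Hopf theorem, $\omega$ has as many zeros as poles on the annulus $\overline Y$. If $\omega$ has a pole at the puncture, it has a zero in $Y$. There $G$ has a zero or a pole, so $G\omega$ or $G^{-1}\omega$ has a multiple zero. If $\omega$ has no pole, then $G$ vanishes to order at least two at the puncture, because $G^{-1}\omega$ has a double pole there. Then $G\omega$ has a multiple zero. So Case 1 is impossible.

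\medskip
{\bf Case 2: two helicoids.} Parametrize $c:[0,\ell]\to\sigma$ by arclength from $x$ to $z$, so that $\ell\to1$. Put
$$\rho(\tau)=\min(\tau,\ell-\tau),\qquad I=[\Lambda s(x),\ \ell-\Lambda s(z)].$$
Let $D_\tau(a)$ be the disk of radius $a\rho(\tau)$ about $c(\tau)$ in the tangent plane of $M$.

\medskip
{\bf Claim 7:} Let $\epsilon>0$. If $\Lambda$ is large, and then $n$ is large, the following holds for every $\tau\in I$. The surface $M$ contains two graphs $S_\tau,S'_\tau$ over $D_\tau(1/4)$, with height at most $\epsilon\rho(\tau)$ and gradient at most $\epsilon$. The first passes through $c(\tau)$. The second passes through the point of $c'$ at the same distance along $\sigma$ from the nearer tip.

{\it Proof.} By symmetry it suffices to consider a sequence with $\tau\le\ell/2$ and $\tau/s(x)\to\infty$. Parametrize $c'$ from $x$ as well.

Let $R$ be the strip along $c$, and $E'$ the end on its other side. Work in the universal cover. The distance from $c$ to the geodesic $\partial E'$ is convex, and is $O(s(x))$ and $O(s(z))$ at the two endpoints. So it is $o(\tau)$ at $c(\tau)$. Also $c(\tau)$ is at distance $\tau$ from $x$ and $\ell-\tau$ from $z$. Hence the distance from the disk of radius $\tau/2$ about $c(\tau)$ to any tip on these two geodesics, divided by the scale of that tip, tends to infinity.

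In particular this disk does not reach the short sides of $R$. A geodesic that enters $E$ or $E'$ never leaves it, so the disk lies in $E\cup R\cup E'$. The tips exhaust the curvature of $E$ and $E'$, and $\mu(R)$ is arbitrarily small. Thus the curvature of the disk tends to zero. By (C), after scaling by $1/\tau$ it converges to a flat disk. The same holds at $c'(\tau)$.

It remains to see that the two flat disks coincide and have the same normal $N$. If $\tau$ does not tend to zero, this follows from $(*)$ and Lemma \ref{flat}. Suppose $\tau\to0$, and scale by $1/\tau$. By (C), the part of $E$ over the arc of $\sigma$ from $c'(\tau)$ through $x$ to $c(\tau)$ becomes flat away from $x$, while curvature $\pi$ concentrates at $x$. So its curve $u=1$ converges to a plane curve made of a unit half-circle and two tangent unit segments. Going back along the normal segments at its two endpoints, we arrive at the same point. \qed

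\medskip
Fix a small $\eta>0$, and let $\delta$ be given by the Area Dragging Lemma. Apply Claim 7 with $\epsilon<\min(\eta,\delta/4)$, and fix $\Lambda$ large.

Since $M$ is embedded, $S_\tau$ and $S'_\tau$ are equal or disjoint. For $\tau=\Lambda s(x)$ they are consecutive turns of one half of the helicoid at $x$. By continuation they are disjoint for all $\tau\in I$. Choose $N$ to point from $S_\tau$ toward $S'_\tau$, and call this direction up. By the proof of Claim 7, $N$ also points up on $S'_\tau$.

Let $\Sigma_\tau$ be the part of $M$ strictly between $S_\tau$ and $S'_\tau$. It is a compact minimal surface in a thin slab, with boundary over $\partial D_\tau(1/4)$. For $\tau=\Lambda s(x)$ it is a single graph of small gradient, namely a turn of the other half of the helicoid. Here we use that all of $M$ converges to the helicoid with multiplicity one.

We now drag this graph from $x$ to $z$. Suppose $\Sigma_\tau$ is a single graph with gradient at most $\eta$ over $D_\tau(1/8)$. Let $\tau'\in I$ with $|\tau'-\tau|\le\rho(\tau)/100$. Then $\Sigma_{\tau'}$ is a single graph with gradient at most $1$ over $D_{\tau'}(1/16)$. By the Area Dragging Lemma it is a single graph with gradient at most $\eta$ over $D_{\tau'}(1/8)$. There is no loss in this step, so the conclusion holds for all $\tau\in I$. Thus exactly one sheet of $M$ passes between the two lips of the slit.

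For $\tau\in I$, take the segment on the normal line at $c(\tau)$ that starts just above $S_\tau$ and ends just above $S'_\tau$. These segments form a wall $\Omega_0$. It meets $M$ in exactly two arcs, one on the middle sheet and one on the graphs $S'_\tau$. Along both arcs the velocity is $\dot c+O(\eta)$, and the conormal toward the positive side of $\Omega_0$ is $N(c)\times\dot c+O(\eta)$. So the flux of $M$ across $\Omega_0$ is
$$2\int_I N(c(\tau))\times\dot c(\tau)\,d\tau+O(\eta).$$
The arc $c$ converges to a horizontal unit segment, and $N(c(\tau))$ converges to a fixed vertical unit vector for $0<\tau<1$. So this flux is within $O(\eta)+o(1)$ of a horizontal vector of length $2$.

The long sides of $\Omega_0$ are obtained by pushing, in the direction $N$, the arc $c(I)$ and an arc that runs next to $c'$ in the graphs $S'_\tau$. Join these two arcs near $x$ and near $z$ by following $\sigma$ around the tips. We get a loop homotopic to $\sigma$. Its push-off bounds $\Omega_0$ together with two caps. Since $\Lambda$ is fixed and $(M,x)$, $(M,z)$ converge smoothly, the caps can be chosen to meet $M$ in curves of total length $O(s(x)+s(z))$. So the flux across the caps tends to zero. For small $\eta$ and large $n$ the total flux is not vertical. This contradicts Lemma \ref{flux}, and Case 2 is impossible.

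\medskip
Hence there is no sequence with $r_n/(g_n+1)\to\infty$, which proves $r\le C(g+1)$. When $r\ge2$, assertion (1) follows from $\int_M|K|=4\pi(g+r-1)$. The index is at most a universal multiple of the total curvature \cite{T}, and at least $\frac23(g+r)-1$ \cite{ChM}. This proves (2). \qed

\end{document}
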